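\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\R}{{\mathbb R}}
\newcommand{\hn}{{\mathcal H}^{n-1}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\sm}{\setminus}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\res}{\llcorner}
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}

\title[Quasi-static fracture in linearized elasticity]
{Quasi-static growth of brittle fractures in three-dimensional
linearized elasticity: existence and closedness results}
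\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Francfort--Marigo model of brittle fracture in
linearized elasticity has a quasi-static evolution in every space
dimension, with no restriction on the shape of the cracks or on the size
of the displacement. In dimensions two and three we show that the cracks
of every such evolution are essentially closed. For regular Dirichlet data
this gives an evolution with compact cracks. The main tools are a
piecewise Korn--Poincar\'e inequality valid in any dimension, and a count
of the ways in which a time dependent load can feed a small crack.
\end{abstract}
\maketitle

{\small\noindent{\bf Keywords:} brittle fracture, quasi-static evolution,
linearized elasticity, free-discontinuity problems, Korn inequalities,
strong solutions.}

\section{INTRODUCTION}

In the model of Francfort and Marigo \cite{FM} a crack evolves by
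minimizing, at each time, the sum of the elastic energy and of its own
area, under an irreversibility constraint. The first existence theorem is
due to Dal Maso and Toader \cite{DT}. It concerns anti-plane shear in two
dimensions and compact {\it connected\/} cracks (cracks with a bounded
number of components, in the published version). Chambolle \cite{Ch}
extended it to plane elasticity.

Francfort and Larsen \cite{FL} removed the topological restriction for
scalar displacements in any dimension, and finite elasticity was treated
in \cite{DFT}. These are {\it weak\/} solutions: the cracks are only
rectifiable, and might be dense. Two further results are the closest to
ours. Babadjian and Giacomini \cite{BG} obtained {\it strong\/} solutions,
with closed cracks, for anti-plane shear in dimension two. Friedrich and
Solombrino \cite{FS} obtained weak solutions for linearized elasticity in
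dimension two, using the planar piecewise Korn inequality of \cite{Fr}.
Strong solutions of the static problem are known in every dimension
\cite{DCL,CFI,CCI,CC3}. To our knowledge, the following questions about
the evolution were open: weak existence for linearized elasticity in
dimension $n\ge3$; closedness for linearized elasticity, even for $n=2$;
and closedness for $n=3$, even in the scalar case.

Our purpose is to answer these questions. Let $\Om\subset\R^n$, $n\ge2$,
be a bounded Lipschitz domain, let $\partial_D\Om$ be relatively open in
$\partial\Om$, and let $\partial_N\Om:=\partial\Om\sm\partial_D\Om$. The
{\it elasticity tensor\/} $\mathbb C$ is constant, symmetric, and positive
definite on symmetric matrices. As in \cite{FL}, we regard the traction
free boundary as a crack that costs nothing. Thus $\K$ is the class of
Borel sets $K$ with $\partial_N\Om\subset K\subset\overline\Om$ and
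$\hn(K)<\infty$. We set
$$
\V:=\{w\in GSBD^2(\R^n):w=0\hbox{ a.e.\ outside }\Om\},\qquad
\V(K):=\{w\in\V:\hn(J_w\sm K)=0\}.
$$
The {\it total energy\/} for a boundary displacement $g\in H^1(\Om;\R^n)$ is
\begin{equation}\label{E}
\E(g,K):=\min_{w\in\V(K)}\int_\Om\mathbb Ce(g+w)\cdot e(g+w)\,dx
+\hn(K\sm\partial_N\Om),
\end{equation}
where $e(\cdot)$ is the symmetric gradient. If $K$ is compact, this is the
classical problem of elasticity in $\Om\sm K$, with boundary value $g$ on
$\partial_D\Om\sm K$ (Remark~\ref{strong}).

\begin{theorem}\label{main1}
Let $n\ge2$, let $g\in AC([0,1];H^1(\Om;\R^n))$, and let $K_0\in\K$ be
rectifiable. There is a function $K\colon[0,1]\to\K$, with rectifiable
values, such that
\begin{itemize}
\item[(a)] $K_0\subset K(s)\subset K(t)$ for $0\le s\le t\le1$;
\item[(b)] $\E(g(0),K(0))\le\E(g(0),K)$ for all $K\in\K$ with $K\supset K_0$;
\item[(c)] for $t>0$, $\E(g(t),K(t))\le\E(g(t),K)$ for all $K\in\K$ with
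$K\supset\bigcup_{s<t}K(s)$;
\item[(d)] $t\mapsto\E(g(t),K(t))$ is absolutely continuous;
\item[(e)] $\frac d{ds}\E(g(t),K(s))|_{s=t}=0$ for a.e.\ $t$.
\end{itemize}
Every function satisfying {\rm(a)--(e)} also satisfies
\begin{itemize}
\item[(f)] $\frac d{dt}\E(g(t),K(t))=2\int_\Om\mathbb Ce(u(t))\cdot
e(\dot g(t))\,dx$ for a.e.\ $t$,
\end{itemize}
where $u(t)=g(t)+w(t)$ and $w(t)$ is a minimizer in (\ref{E}) for $(g(t),K(t))$.
\end{theorem}

For closedness up to the boundary we use the following hypothesis:
\begin{equation}\label{H}
\partial_D\Om\hbox{ is of class }C^1,\qquad
\|\nabla g(0)\|_{L^\infty}+\int_0^1\|\nabla\dot g(t)\|_{L^\infty}\,dt<\infty.
\end{equation}

\begin{theorem}\label{main2}
Assume in addition that $n\in\{2,3\}$ and that $K_0$ is compact. Let $K$ be
any function with rectifiable values satisfying {\rm(a)--(e)}, and let
$K^*(t):=K_0\cup\operatorname{spt}(\hn\res K(t))$. Then
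$$
\hn\big((K^*(t)\,\triangle\,K(t))\cap\Om\big)=0\qquad\hbox{for every }t.
$$
If (\ref{H}) holds, then $\hn(K^*(t)\,\triangle\,K(t))=0$ for every $t$.
In this case $K^*$ is an evolution of compact cracks which satisfies
{\rm(a)--(f)}.
\end{theorem}

The conclusions of \cite[Theorem 1.1]{DT} therefore hold, without
connectedness, for the three-dimensional problem posed in \cite{FM}. The
scalar case is discussed in Remark~\ref{scalar}. We do not prove closedness
for $n\ge4$, nor a uniform lower density bound such as the one obtained in
\cite{BG} for anti-plane shear.

Theorem~\ref{main1} is proved by the time discretization of \cite{FM,DT}.
The transfer of jumps of \cite{FL} rests on the coarea formula, which has
no analogue for $e(u)$. We replace it by a {\it piecewise Korn--Poincar\'e
inequality\/} whose pieces have almost no boundary outside the jump set
(Section~\ref{korn}). The evolution is then constructed in
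Sections~\ref{conv} and~\ref{evol}.

For Theorem~\ref{main2}, the planar argument of \cite{BG} is not available,
since a surface in $\R^3$ cannot avoid a crack of small area. We divide
time into finitely many intervals and remove, in each of them, the new
crack formed in a small ball. Suppose that the crack has density $\e$ in
the ball. At the length scale $\ell$ it provides about $\e\ell^{2-n}$
degrees of freedom through which the ball can be loaded, and together they
carry an energy of order $\e\ell$. A determinant estimate shows that each
of them can be used only a few times. The total cost of the removal is
thus about $\e^2\ell^{3-n}$, which is much smaller than $\e$ when $n\le3$.
This is made precise in Sections~\ref{decay}--\ref{closed}.

\section{NOTATION AND PRELIMINARIES}

``Rectifiable'' means countably $(\hn,n-1)$-rectifiable. Inclusions between
jump sets and cracks are understood up to $\hn$-null sets. We write
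$\partial^*E$ for the essential boundary of $E$, and $\lambda q$ for the
cube concentric with $q$ and $\lambda$ times as large. We use
$$
(\xi|\xi')_A:=\int_{A\cap\Om}\mathbb C\xi\cdot\xi'\,dx,\qquad
\|\xi\|_A^2:=(\xi|\xi)_A,
$$
and omit $A$ when $A=\Om$. A {\it rigid motion\/} is an affine map $a$ with
$e(a)=0$. For an affine map $a$ and a set $A\subset B_1$ we have
\begin{equation}\label{affine}
\sup\nolimits_{B_1}|a|\le C|A|^{-1}\sup\nolimits_A|a|.
\end{equation}
In particular the $L^2$ norms on sets $A$ with $|A|\ge c$ are uniformly
equivalent on affine maps.

For sets of finite perimeter we refer to \cite{AFP}, and for $GSBD$ to
\cite{DM}. A function $u\in GSBD^2$ has $e(u)\in L^2$ and a rectifiable jump
set $J_u$ of finite measure. On a.e.\ line with direction $\xi$ the function
$u\cdot\xi$ is locally $SBV$, jumps only on $J_u$, and has derivative
$e(u)\xi\cdot\xi$. We need the following three results.

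\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CCS}}]\label{CCS}
Let $A$ be a bounded Lipschitz domain. For every $u\in GSBD^2(A)$ there are
$\omega\subset A$ and $\hat u\in H^1(A;\R^n)$ such that $\hat u=u$ on
$A\sm\omega$,
$$
\hn(\partial^*\omega)\le C\hn(J_u),\qquad
\|e(\hat u)\|_{L^2(A)}\le C\|e(u)\|_{L^2(A)}.
$$
Hence $|\omega|\le C\hn(J_u)^{n/(n-1)}$, and there is a rigid motion $a$ with
$\|u-a\|_{L^2(A\sm\omega)}\le C\operatorname{diam}(A)\|e(u)\|_{L^2(A)}$.
The constant depends only on the shape of $A$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CC2}}]\label{CC}
Let $B$ be a ball and let $\|e(u_k)\|_{L^2(B)}+\hn(J_{u_k})$ be bounded.
Along a subsequence there are a Caccioppoli partition $(P_j)$ of $B$, rigid
motions $a_k^j$, and $u\in GSBD^2(B)$ such that $u_k-a_k^j\to u$ a.e.\ in
$P_j$, $|a_k^i-a_k^j|\to\infty$ a.e.\ for $i\ne j$, and $e(u_k)\wto e(u)$
weakly in $L^2$.
\end{theorem}

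\begin{theorem}[{\cite[Theorem 1.1]{CC1}}]\label{dens}
Every $u\in GSBD^2(B)$ is the limit in measure of functions
$u_k\in SBV^2(B;\R^n)$ with $J_{u_k}$ closed in $B$,
$u_k\in W^{1,\infty}(B\sm J_{u_k};\R^n)$, $e(u_k)\to e(u)$ in $L^2$, and
$\hn(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

If $x\in\partial\Om$ and $r$ is small, the trace inequality outside $\Om$
gives, for every set $E$ of finite perimeter and balls centred at $x$,
\begin{equation}\label{trace}
\hn\big(B_r\cap\partial^*(E\cap\Om)\sm\partial^*E\big)\le
C\hn(\partial^*E\cap B_{2r}\sm\overline\Om)+Cr^{-1}|E\cap B_{2r}\sm\Om|.
\end{equation}

\begin{remark}\label{strong}{\rm
If $K\in\K$ is compact, then $\V(K)$ consists of the functions
$w\in H^1_{loc}(\R^n\sm K;\R^n)$ with $e(w)\in L^2$ that vanish outside
$\Om$. One inclusion follows from Theorem~\ref{CCS}. The other follows by
slicing, since a.e.\ line meets $K$ in finitely many points.}
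\end{remark}

\section{A PIECEWISE KORN--POINCAR\'E INEQUALITY}\label{korn}

A planar inequality of the following type, which also controls $\nabla u$,
is proved in \cite{FS}. We shall need the explicit dependence on $\eta$ in
Section~\ref{removal}.

\begin{theorem}\label{PK}
Let $n\ge2$ and $M,\lambda>0$. Let $u\in GSBD^2(B_1)$ satisfy
$\hn(J_u)\le M$ and $\|e(u)\|_{L^2}\le\lambda$, and let $0<\eta<1/2$. There
are a partition of $B_1$ into $m\le C\eta^{-n}$ sets $P_l$ of finite
perimeter and rigid motions $a_l$ such that
$$
\hn\Big(B_1\cap\bigcup_l\partial^*P_l\sm J_u\Big)\le\eta,\qquad
\Big|\Big\{\big|u-\sum_la_l\one_{P_l}\big|>\lambda\,e^{C\log^2\eta}\Big\}\Big|\le\eta.
$$
Here $C$ depends only on $n$ and $M$.
\end{theorem}

\begin{proof}
We construct a weight with small integral such that $u$ is almost rigid
along every path which is short for this weight and avoids $J_u$. The
pieces are then cut out along level sets of the weighted distance.

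\step{Step 1: good and bad cubes}
We may take $\lambda=1$. Extend $u$ by zero to $B_2$. By
Theorem~\ref{dens} we may assume that $K:=J_u$ is closed in $B_2$, that
$\nabla u$ is bounded, and that $\mu:=\hn\res K+|e(u)|^2dx$ has mass at most
$C$. We use the half-open dyadic cubes that meet $B_1$ and have level
$j\ge k$, i.e., side $2^{-j}$. The large integer $k$ will be chosen below.

A cube $q$ of level $j$ is {\it good\/} if
$\mu(7q)\le\theta_02^{-j(n-1)}$, and {\it bad\/} otherwise. If
$\theta_0=\theta_0(n)$ is small, Theorem~\ref{CCS} gives a rigid motion $a_q$
with $|u-a_q|\le C2^{-j/2}$ on $7q$, except on a set of measure
$2^{-n-3}|q|$. If $q'$ is a good cube of level $j$ or $j+1$ whose closure
meets $\overline q$, then (\ref{affine}) gives
\begin{equation}\label{adj}
\sup\nolimits_q|a_q-a_{q'}|+2^{-j}|\nabla a_q-\nabla a_{q'}|\le C2^{-j/2}.
\end{equation}
Let $Z_j$ be the union of the closures of the bad cubes of level $j$, and let
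$$
U_j:=\bigcup_{i\ge j}\{\dist(\cdot,Z_i)<2^{-i}\}.
$$
There are at most $C2^{j(n-1)}$ bad cubes of level $j$, so that
$|U_j|\le C2^{-j}$. For large $j$ the set $U_j$ lies within distance $C2^{-j}$
of $K$. For $x\notin Z_j$ let $a_j^x:=a_q$, where $q$ is the cube of level
$j$ containing $x$. By (\ref{adj}) and approximate continuity,
\begin{equation}\label{point}
|u(x)-a_k^x(x)|\le C\qquad\hbox{for a.e.\ }x\in B_1\sm U_k.
\end{equation}

\step{Step 2: the weight}
Fix $L\ge2^k$ and put $L_j:=Lj^2$ and $\kappa_j:=L_j^{-3n}$. Consider two
good cubes $q,q'$ of level $j$ within distance $L_j2^{-j}$ of the same bad
cube of level $j$. With $b:=a_q-a_{q'}$, their {\it hinge\/} is the set
$$
\{x:\dist(x,q)\le L_j2^{-j},\ |b(x)|<\kappa_j2^{-j}|\nabla b|\}.
$$
The largest singular value of a nonzero skew matrix has multiplicity at
least two. Hence a hinge lies within distance $C\kappa_j2^{-j}$ of an affine
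space of dimension $n-2$, and is covered by $C(L_j/\kappa_j)^{n-2}$ balls of
radius $\kappa_j2^{-j}$. There are at most $C2^{j(n-1)}L_j^{2n}$ pairs of
level $j$. All hinges are thus covered by balls $B_{r_i}(x_i)$ with
$\sum_ir_i^{n-1}\le C\sum_jL_j^{-2}\le C/L$. Set
$$
\rho:=1+\sum_{j\ge k}j^{-2}2^j\one_{U_j},\qquad
\hat\rho:=\rho/L+\sum_ir_i^{-1}\one_{B_{2r_i}(x_i)}.
$$
Both sums are locally finite in $B_1\sm K$, and $\int_{B_1}\hat\rho\le C/L$.

\step{Step 3: short paths}
Let $\gamma$ be a path in $B_1\sm K$, parametrized by arc length, with
$\int_\gamma\hat\rho<1$ and with end-points $x,x'\notin U_k$. We claim that
\begin{equation}\label{path}
|a_k^x(x')-a_k^{x'}(x')|\le e^{C\log^2L}.
\end{equation}
The path has length at most $L$, and its length in $U_j$ is at most
$L_j2^{-j}$. Call {\it $j$-excursion\/} a connected component $I=(s_-,s_+)$
of $\gamma^{-1}(U_j)$ on which $\gamma$ meets $Z_j$. The points
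$\gamma(s_\pm)$ are not in $U_j$, so $I$ has length at least $2^{-j}$.
Therefore its weight $W(I):=\int_I\rho(\gamma(s))\,ds$ lies in $[j^{-2},L]$,
and there are at most $L_j$ such excursions. There are none for $j$ large.
If a $j$-excursion exists, then $\gamma$ avoids the hinges of level $j$,
since otherwise $\int_\gamma\hat\rho\ge1$. Put
$$
b_I:=a_j^{\gamma(s_+)}-a_j^{\gamma(s_-)},\qquad
\beta(I):=\sup_{s\in I}|b_I(\gamma(s))|+2^{-j}|\nabla b_I|.
$$
Let $\beta_j(p)$ be the maximum of $\beta(I)$ over the $j$-excursions with
$W(I)\le2^{-p}L$, and zero if there are none. Thus $\beta_j(p)=0$ if
$2^p>L_j$.

Take such an excursion $I$. Let $c\in I$ divide it into two parts of equal
weight, and let $y:=\gamma(c)$. Let
$I=I_j\supset I_{j+1}\supset\dots\supset I_h$ be the maximal chain of
excursions of consecutive levels that contain $c$. Then $y\notin Z_{h+1}$.
Let $s_i$ be the left end-point of $I_i$, and let $s_{h+1}:=c$.

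Fix $i$ with $j\le i\le h$. At $\gamma(s_i)\notin U_i$ we can pass from level
$i$ to level $i+1$ by (\ref{adj}). On $[s_i,s_{i+1}]$ the path avoids
$Z_{i+1}$, except on at most $L_{i+1}$ excursions of level $i+1$. These are
contained in $(s_-,c)$, so their weight is at most $W(I)/2$. The rest of the
interval is covered by $CL_i$ steps of type (\ref{adj}). All this takes
place within distance $L_i2^{-i}$ of $y$. Hence
$$
|a_{i+1}^{\gamma(s_{i+1})}(y)-a_i^{\gamma(s_i)}(y)|
\le CL_i^2\big(2^{-i/2}+\beta_{i+1}(p+1)\big).
$$
The same argument applies from the right, and both chains end with
$a_{h+1}^y$. Summing over $i$ we obtain a bound for $|b_I(y)|$. Since $y$ is
not in the hinge, $2^{-j}|\nabla b_I|\le\kappa_j^{-1}|b_I(y)|$, and so
$\beta(I)\le CL_j^{3n+1}|b_I(y)|$. We have proved that
$$
\beta_j(p)\le\sum_{i\ge j}CL_i^{3n+3}\big(2^{-i/2}+\beta_{i+1}(p+1)\big).
$$
We iterate this inequality, starting from $\beta_k(0)$. The resulting terms
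are indexed by sequences $k\le i_0<\dots<i_p=i$ with $2^p\le L_i$, and there
are at most $i^p$ of them for given $i$ and $p$. Therefore
$$
\beta_k(0)\le\sum_{i\ge k}\ \sum_{p\le\log_2L_i}(CiL_i^{3n+3})^{p+1}2^{-i/2}
\le\sum_{i\ge1}e^{C\log^2(Li)}2^{-i/2}\le e^{C\log^2L}.
$$
The whole path consists of at most $L_k$ excursions of level $k$ and of
$C2^kL$ steps of type (\ref{adj}). This gives (\ref{path}).

\step{Step 4: the partition}
Choose $2^{-k}$ comparable to $\eta$ and such that $|U_k|\le\eta/2$, and take
$L=C2^{kn}/\eta$. For each cube $q$ of level $k$ for which
$T_q:=q\cap B_1\sm(U_k\cup K)$ is not empty, let $\phi_q$ be the minimum of
$1$ and of the $\hat\rho$-distance from $T_q$ within $B_1\sm K$. This function
is locally Lipschitz in $B_1\sm K$, and $|\nabla\phi_q|\le\hat\rho$. By the
coarea formula some set $E_q:=\{\phi_q<s_q\}$, $0<s_q<1$, has perimeter at
most $C/L$ in $B_1\sm K$. It has finite perimeter in $B_1$, because
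$\hn(K)<\infty$. By (\ref{point}) and (\ref{path}),
$|u-a_q|\le e^{C\log^2L}$ a.e.\ on $E_q\sm U_k$.

The sets $E_q$ cover $B_1\sm(U_k\cup K)$, and their perimeters outside $K$
add up to at most $C2^{kn}/L\le\eta/2$. We order them, remove from each one
the previous ones, and take the complement of their union as a last piece.
\end{proof}

\section{CONVERGENCE OF MINIMIZERS}\label{conv}

In this section $(K_k)$ is a sequence in $\K$ with bounded measure. At a
point $x$ of a rectifiable set, $B_r^\pm(x)$ are the half balls determined by
the normal. The following notion is a variant of the convergences of
cracks introduced in \cite{DFT,GP}.

\begin{definition}
A rectifiable set $\Gamma\subset\overline\Om$ is carried by $(K_k)$ if the
following holds for $\hn$-a.e.\ $x\in\Gamma$ and every $\eta>0$. For all small
$r$, and then for all large $k$, there is a set $E\subset B_r(x)$ of finite
perimeter with
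$$
|E\,\triangle\,B_r^+(x)|\le\eta r^n,\qquad
\hn(\partial^*E\cap B_r(x)\sm K_k)\le\eta r^{n-1}.
$$
\end{definition}

This property is preserved under countable unions, passage to
subsequences, and enlargement of the sets $K_k$. A rectifiable set contained
in every $K_k$ is carried by $(K_k)$: take for $E$ one side of a $C^1$
hypersurface. If $\Gamma$ is carried by $(K_k)$ and $\mu$ is a weak$^*$ limit
point of $\hn\res K_k$, then $\mu$ has lower density at least $1$ at a.e.\
point of $\Gamma$, by the lower semicontinuity of the perimeter. By
\cite[Theorem 2.56]{AFP},
\begin{equation}\label{lsc}
\hn\res\Gamma\le\mu,\qquad\hbox{and so}\qquad
\hn(\Gamma)\le\liminf_k\hn(K_k).
\end{equation}

\begin{lemma}\label{comp}
Let $w_k\in\V(K_k)$ with $\|e(w_k)\|$ bounded. There is $w\in\V$ such that,
along a subsequence, $e(w_k)\wto e(w)$ and $J_w$ is carried by $(K_k)$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{CC} in a ball containing $\overline\Om$, and call $w$ the
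limit. If $|P_j\sm\Om|>0$, then $a_k^j$ converges. Thus there is only one such
$j$, and we may take $a_k^j=0$ for it. Then $w\in\V$. We may also assume that
$\hn\res K_k+|e(w_k)|^2dx$ converges weakly$^*$ to a finite measure.

At $\hn$-a.e.\ $x\in J_w$ this measure has upper $(n-1)$-density less than
some $M<\infty$. Moreover there are indices $j^\pm$ such that $P_{j^\pm}$ has
density one in $B_r^\pm(x)$ as $r\to0$ \cite[Theorem 4.17]{AFP}. Let
$c_k^\pm:=a_k^{j^\pm}+w^\pm(x)$. The difference $c_k^+-c_k^-$ either is the
nonzero constant $w^+(x)-w^-(x)$, or diverges a.e.

Fix $\eta$ and $0<\sigma\le\eta$. For $r$ small and $k$ large we have
$|w_k-c_k^\pm|\le\sigma$ on $B_r^\pm(x)$, except on a set of measure
$\sigma r^n$. Apply Theorem~\ref{PK} to $w_k(x+r\,\cdot)$, with
$\lambda=C\sqrt r$. We get $m\le C\eta^{-n}$ pieces, on which
$|w_k-a_l|\le C_\eta\sqrt r$ except on a set of total measure $\eta r^n$.

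Suppose that one piece contains, in each half ball, a set of measure
$\eta r^n/m$ of non-exceptional points. Then (\ref{affine}) gives
$\sup_{B_r(x)}|c_k^+-c_k^-|\le C_\eta(\sigma+\sqrt r)$. This is false for
$\sigma,r$ small and $k$ large. Let $E$ be the union of the pieces whose
non-exceptional points in $B_r^-(x)$ have measure less than $\eta r^n/m$. Then
$|E\triangle B_r^+(x)|\le C\eta r^n$ and
$\hn(\partial^*E\cap B_r(x)\sm K_k)\le\eta r^{n-1}$.
\end{proof}

Taking $K_k=K$ and using (\ref{lsc}), we see that $e(\V(K))$ is closed in
$L^2$. Hence the minimum in (\ref{E}) is attained. The next lemma adapts the
transfer of jumps of \cite{FL}.

\begin{lemma}\label{transfer}
Let $\Gamma$ be carried by $(K_k)$ and let $v\in\V$. There are $v_k\in\V$ with
$e(v_k)\to e(v)$ in $L^2$ and
$\limsup_k\hn(J_{v_k}\sm K_k)\le\hn(J_v\sm\Gamma)$.
\end{lemma}
\begin{proof}
By a diagonal argument it is enough to obtain both conclusions up to an
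error $C\eta$. For a.e.\ $x\in J_v\cap\Gamma$ and all small $r$, the ball
$B=B_r(x)$ has the following properties.
\begin{itemize}
\item[(i)] $\hn(J_v\cap B)\ge cr^{n-1}$ and
$\hn(J_v\cap\overline B\sm B_{(1-\eta)r}(x))\le C\eta r^{n-1}$.
\item[(ii)] There are $v^\pm\in H^1(B;\R^n)$ with
$|B^\pm\cap\{v\ne v^\pm\}|\le C\eta^2r^n$ and
$\|e(v^\pm)\|_{L^2(B)}\le C_\eta\|e(v)\|_B$.
\item[(iii)] For large $k$ there is $E_k$ with
$|E_k\triangle B^+|\le C\eta^2r^n$ and
$\hn(\partial^*E_k\cap B\sm K_k)\le C\eta r^{n-1}$.
\end{itemize}
For (ii), apply Theorem~\ref{CCS} to the two caps of $B$ at distance
$\eta^2r$ from the tangent plane, where $J_v$ has measure $o(r^{n-1})$. Then
extend the resulting functions to $B$, using Korn's inequality. If $x\in\Om$
we require $B\subset\Om$. If $x\in\partial\Om$ we let $B^+$ be the inner half
ball and take $v^-=0$. In this case we can arrange that $E_k\subset\Om$, by
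using the definition in $B_{2r}(x)$ together with (\ref{trace}).

By Vitali's theorem, finitely many of these balls with disjoint closures
cover $J_v\cap\Gamma$ up to a set of measure $\eta$. By (i),
$\sum r^{n-1}\le C\hn(J_v)$. The radii can be taken so small that the norm of
$e(v)$ on the union of the balls is less than $\eta/C_\eta$.

In each ball $\tilde v_k:=v^+\one_{E_k}+v^-\one_{B\sm E_k}$ differs from $v$
on a set of measure $C\eta^2r^n$. By Fubini's theorem there is
$r'\in((1-\eta)r,r)$ such that the traces of $\tilde v_k$ and $v$ on
$\partial B_{r'}(x)$ differ on a set of measure at most $C\eta r^{n-1}$. Define
$v_k:=\tilde v_k$ in the balls $B_{r'}(x)$, and $v_k:=v$ elsewhere. Then
$v_k\in\V$, $\|e(v_k)-e(v)\|\le C\eta$, and
$\hn(J_{v_k}\sm K_k)\le\hn(J_v\sm\Gamma)+C\eta$.
\end{proof}

\section{IRREVERSIBLE QUASI-STATIC EVOLUTION}\label{evol}

The minimizing strain in (\ref{E}) is $\xi=\Pi_Ke(g)$, where $\Pi_K$ is the
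projection onto the orthogonal complement of $e(\V(K))$. We call $(g,K)$
{\it stable\/} if $\E(g,K)\le\E(g,K')$ whenever $K'\supset K$. This means that
\begin{equation}\label{stab}
\|\xi\|^2\le\|e(g+v)\|^2+\hn(J_v\sm K)\qquad\hbox{for all }v\in\V.
\end{equation}
Add a multiple of $\psi$ to the minimizer and optimize the multiple. This gives
\begin{equation}\label{S}
|(\xi|e(\psi))|\le\hn(J_\psi\sm K)^{1/2}\|e(\psi)\|\qquad\hbox{for all }\psi\in\V.
\end{equation}
If $K'\supset K$ and $\xi'=\Pi_{K'}e(g')$, then
$\xi'-\Pi_{K'}\xi=\Pi_{K'}e(g'-g)$, and (\ref{S}) bounds $\xi-\Pi_{K'}\xi$. Hence
\begin{equation}\label{cont}
\|\xi'-\xi\|\le\|e(g'-g)\|+\hn(K'\sm K)^{1/2}.
\end{equation}
Given an evolution, we write $e_t:=e(u(t))$.

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $K'\in\K$ be rectifiable. By Lemma~\ref{comp} and (\ref{lsc}), $\E(g,\cdot)$
has a minimizer among the sets containing $K'$, of the form $K'\cup J_w$.
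Let $K(0)$ be such a minimizer for $g(0)$ and $K_0$. This gives (b).

For $k\ge1$ set $K^k_0:=K(0)$, and let $K_i^k$ be such a minimizer for
$g(i/k)$ and $K^k_{i-1}$. Let $g_k(t)$, $K_k(t)$, $e_k(t)$ be the datum, the
crack, and the strain at time $\lfloor kt\rfloor/k$. The pairs
$(g_k(t),K_k(t))$ are stable, and $\|e_k(t)\|\le\|e(g_k(t))\|\le C$. Testing
each step with the previous minimizer we get
\begin{equation}\label{disc}
\E(g_k(t),K_k(t))\le\E(g(0),K(0))+2\int_0^t(e_k(s)|e(\dot g(s)))\,ds+o(1).
\end{equation}
By Helly's theorem we may assume that $\hn(K_k(t))\to\lambda(t)$ for all $t$.
Let $D\subset[0,1]$ be a countable dense set containing $0$, $1$, and the
discontinuity points of $\lambda$. By Lemma~\ref{comp} and a diagonal
argument, for $t\in D\sm\{0\}$ there is $w(t)\in\V$ such that
$e_k(t)\wto e_t:=e(g(t)+w(t))$ and $J_{w(t)}$ is carried by $(K_k(t))$. Set
$$
K(t):=K(0)\cup\bigcup_{s\in D,\ 0<s\le t}J_{w(s)}.
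$$
Then (a) holds, $K(t)$ is carried by $(K_k(t))$, and $\hn(K(t))\le\lambda(t)$.

Let $t\in D\sm\{0\}$ and $v\in\V$. By (\ref{stab}) and Lemma~\ref{transfer},
$$
\limsup_k\|e_k(t)\|^2\le\|e(g(t)+v)\|^2+\hn(J_v\sm K(t)).
$$
Thus $w(t)$ is a minimizer in (\ref{E}) and $(g(t),K(t))$ is stable. Taking
$v=w(t)$ we see that $e_k(t)\to e_t$ strongly.

Let $t\notin D$. By (\ref{cont}) and the continuity of $\lambda$ at $t$, the
sequence $e_k(t)$ converges strongly to $e_t:=\lim_{D\ni s\uparrow t}e_s$. Since
$e(\V(K(t)))$ is closed, $e_t=e(g(t)+w(t))$ for some $w(t)\in\V(K(t))$. Since
$K(s)\uparrow K(t)$, inequality (\ref{stab}) passes to the limit as
$s\uparrow t$. So $(g(t),K(t))$ is stable for every $t$.

Write $\E(t):=\E(g(t),K(t))$. From (\ref{disc}) we obtain the inequality
$\le$ in
\begin{equation}\label{bal}
\E(t)=\E(0)+2\int_0^t(e_s|e(\dot g(s)))\,ds.
\end{equation}
For $s<t$, stability at time $s$ tested with $w(t)$ gives
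$$
\E(t)-\E(s)\ge2(e_t|e(g(t)-g(s)))-\|e(g(t)-g(s))\|^2.
$$
By (\ref{cont}), $t\mapsto e_t$ is continuous outside a countable set.
Summing over finer and finer partitions we get the inequality $\ge$ in
(\ref{bal}). This proves (d) and (f). Condition (c) follows by letting
$s\uparrow t$ in $\E(s)\le\E(g(s),K)$.

Finally, every function satisfying (a)--(d) is stable at all times, and
$$
\E(g(t),K(s))=\E(s)+2(e_s|e(g(t)-g(s)))+O(\|e(g(t)-g(s))\|^2).
$$
Suppose that $\E$ and $g$ are differentiable at $t$ and that $e_s\to e_t$ as
$s\to t$. Then the derivative in (e) exists and equals
$\E'(t)-2(e_t|e(\dot g(t)))$. Hence (e) and (f) are equivalent.
\end{proof}

\section{SOME DECAY PROPERTIES}\label{decay}

From now on $n\in\{2,3\}$ and $K(\cdot)$ is as in Theorem~\ref{main2}. We fix
$T\in[0,1]$ and put $K:=K(T)$. We also fix a compact subset $O$ of
$\Om\sm K_0$, or of $\overline\Om\sm K_0$ if (\ref{H}) holds. All balls have
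radius less than a small $r_0$ and lie in a small neighbourhood of $O$. In
particular they avoid $K_0$, and they avoid $\partial\Om$ if (\ref{H}) is not
assumed. Near each of them $\partial\Om$ is either empty or a graph with
Lipschitz constant at most $1/100$. Constants may depend on $O$ and on the
data. Define
$$
F(x,r):=\sup_{t\le T}\|e_t\|^2_{B_r(x)},\qquad
X(x,r):=\sup_{t\le T}\,\inf_{\xi\ \rm const.}\|e_t-\xi\|^2_{B_r(x)},
$$
$$
\theta(x,r):=r^{1-n}\hn(K\cap B_r(x)),\quad\vartheta:=\min\{\theta,1\},\quad
\delta(x,r):=r^{1-n}F(x,r)+r.
$$
Test (\ref{S}) with $u(t)\one_{B_r(x)}$ if $B_r(x)\subset\Om$, and with
$w(t)\one_{B_r(x)}$ otherwise. This gives
\begin{equation}\label{morrey}
F(x,r)\le Cr^{n-1}.
\end{equation}
The rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$ divides both energies by
$r^{n-1}$, and it multiplies the norms in (\ref{H}) by $\sqrt r$.

\begin{lemma}\label{repl}
Let a ball be rescaled to $B_1$. Suppose that either $B':=B_{1/4}\subset\Om$,
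or that $B_{1/4}$ meets $\partial\Om$, $B':=B_1$, and $v=0$ outside $\Om$. Let
$v\in GSBD^2(B')$ with $\theta:=\hn(J_v)$ small. There is
$\hat v\in H^1(B_{1/4};\R^n)$, vanishing outside $\Om$, such that
$$
|\{\hat v\ne v\}|\le C\theta,\qquad\|e(\hat v)\|_{B_{1/4}}\le C\|e(v)\|_{B'}.
$$
In the second case also $\|\hat v\|_{H^1}\le C\|e(v)\|_{B'}$. For a set of radii
$\rho\in(1/8,1/4)$ of measure at least $1/16$, the jump set of
$(v-\hat v)\one_{B_\rho}$ has measure at most $C\theta^2$ outside $J_v$.
\end{lemma}
\begin{proof}
Let $\omega$ and $\hat v$ be given by Theorem~\ref{CCS} on $B'$. In the second
case $\hat v$ vanishes on a fixed fraction of $B_1$, and the $H^1$ bound follows
from Korn's inequality. We then replace $\hat v$ by
$(\hat v-\hat v\circ R)\one_\Om$ and $\omega$ by $\omega\cup R(\omega)$, where $R$
is the vertical reflection across $\partial\Om$.

For most $\rho$ the slice $\omega\cap\partial B_\rho$ has measure and relative
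perimeter at most $C\theta$. By the isoperimetric inequality on the sphere,
its measure is at most $C\theta^2$ if $n=3$, and it is zero if $n=2$.
\end{proof}

The next proof follows the compactness method of \cite{DCL}, keeping track
of the quadratic term given by Lemma~\ref{repl}.

\begin{lemma}\label{dec}
For $0<\alpha\le1/4$ there are $\tau\in(0,1/8)$, $r_0$, and $C$ such that,
with $\vartheta=\vartheta(x,r)$,
\begin{align}
F(x,\tau r)&\le\tau^{n-\alpha}F(x,r)+C\vartheta^2r^{n-1}+Cr^n,\label{decF}\\
X(x,\tau r)&\le\tau^{n+1}X(x,r)+C\vartheta^2r^{n-1}
+C\big(\vartheta+\one_{\{\dist(x,\partial\Om)<r\}}\big)F(x,r).\label{decX}
\end{align}
\end{lemma}
\begin{proof}
Inequality (\ref{decX}) is trivial unless $B_r(x)\subset\Om$. It is enough to
prove both inequalities for each fixed $t$, with the factors $C_*\tau^n$ and
$C_*\tau^{n+2}$, where $C_*$ does not depend on $\tau$. Suppose that one of them
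fails with $C=k$ along a sequence of times and of balls with $r_k\to0$.
Rescale the balls to $B_1$, and call $u_k$ the rescaled displacements. By
(\ref{morrey}), $\vartheta_k\to0$.

For (\ref{decF}), let $\tilde g_k$ be zero if $B_{1/4}\subset\Om$, and the
rescaled boundary datum otherwise. For (\ref{decX}), let $\tilde g_k(x):=\xi_kx$,
where $\xi_k$ is the mean of $e(u_k)$ on $B_1$. Put
$$
\lambda_k:=\|e(u_k-\tilde g_k)\|_{B_1},\qquad v_k:=(u_k-\tilde g_k)/\lambda_k.
$$
The failure of the inequality implies $\vartheta_k/\lambda_k\to0$. It also
implies $\|e(\tilde g_k)\|_{B_1}/\lambda_k\to0$ in the first case, and
$|\xi_k|\vartheta_k^{1/2}/\lambda_k\to0$ in the second.

Let $\hat v_k$ be given by Lemma~\ref{repl}. Pass to a subsequence and, in
the interior case, subtract rigid motions. Then $\hat v_k\wto h$ in
$H^1(B_{1/4})$ and $e(v_k)\wto e(h)$. The rescaled domains converge in
$B_{1/4}$ to the whole ball or to a half-space, and $h$ vanishes outside the
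limit domain. By (\ref{S}), $\operatorname{div}\mathbb Ce(h)=0$ inside it.
Elliptic regularity bounds $e(h)$ on $B_{1/8}$ by a constant independent of
$\tau$. In the interior case it also bounds $\nabla e(h)$. Thus we reach a
contradiction, for $C_*$ large, if $e(v_k)\to e(h)$ strongly in $B_{1/8}$.

Fix a small $s>0$. Choose radii $\rho_k<1/4-2s$ as in Lemma~\ref{repl}, such
that the squared norms of $e(v_k)$, $e(\hat v_k)$, and $e(h)$ on
$B_{\rho_k+s}\sm B_{\rho_k}$ are at most $Cs$. Let $\chi_k$ be a cut-off function
between these two balls, with $|\nabla\chi_k|\le2/s$. Let $h_k\to h$ be
translates of $h$ that vanish outside the rescaled domains. Set
$$
\psi_k:=(v_k-\hat v_k)\one_{B_{\rho_k}}+\chi_k(\hat v_k-h_k).
$$
Then $e(\psi_k)\wto0$ and $|\int e(\psi_k)\,dx|\le C\vartheta_k^{1/2}$. By
(\ref{S}), $|(e(u_k)|e(\psi_k))|\le C\vartheta_k$. Hence
$(e(v_k)-e(h)|e(\psi_k))\to0$. Since $\hat v_k-h_k\to0$ in $L^2$, this yields
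$\limsup_k\|e(v_k)-e(h)\|^2_{B_{1/8}}\le Cs$, and $s$ is arbitrary.
\end{proof}

Iterating (\ref{decF}) we obtain, for $\ell\le R$,
\begin{equation}\label{iter}
\delta(x,\ell)\le C(\ell/R)^{1-\alpha}\delta(x,R)
+C\sum_s(\ell/s)^{1-\alpha}\vartheta(x,s)^2,
\end{equation}
where $s$ runs over the numbers $\tau^iR\ge\ell$, $i\ge0$.

\section{REMOVAL OF SMALL CRACKS}\label{removal}

Given times $0=t_1\le\dots\le t_N=T$, write $K_i:=K(t_i)$, $w_i:=w(t_i)$, and
$e_i:=e_{t_i}$ for $i\ge1$. As before, $K_0$ is the initial crack.

\begin{proposition}\label{heal}
Let $\e$ and $r_0$ be small enough, and let $N\le\e^{-40}$. Let $B=B_r(x_0)$
be contained in $\Om$ or centred on $\partial\Om$, with $\theta(x_0,r)\le\e$ and
$\delta(x_0,r)\le\e^2$. There are $\zeta_i\in\V$, compactly supported in $B$,
such that
\begin{multline*}
\sum_{i=1}^N\Big(\|e(\zeta_i)\|^2+\hn(J_{\zeta_i}\sm K_i)\\
+\hn\big(B_{r/16}(x_0)\cap J_{w_i-\zeta_i}\sm K_{i-1}\big)\Big)\le\e^{1.99}r^{n-1}.
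\end{multline*}
\end{proposition}

\begin{proof}
Rescale $B$ to $B_1$. In the boundary case let $\partial\Om$ be a graph over the
first $n-1$ coordinates. We write $a\lesssim b$ for $a\le C\e^{-c\alpha}b$, where
$c$ is a numerical constant. This absorbs powers of $|\log\e|$. At the end we
choose $\alpha$ so that $c\alpha<1/100$.

Let $\tilde g_i:=0$ in the interior case and $\tilde g_i:=g(t_i)$ in the boundary
case. Put $v_i:=u(t_i)-\tilde g_i$, extended by zero outside $\Om$. Then
$\|e(v_i)\|_B\le C\e$.

\step{Step 1: reduction of the amplitude}
Apply Theorem~\ref{PK} to each $v_i$, with $\eta=\e^{200}$. We obtain a set $S$
with $\hn(S)\le CN\eta$ and decompositions $v_i=\tilde v_i+\pi_i$ in $B_{1/2}$
such that
\begin{equation}\label{amp}
e(\pi_i)=0,\quad J_{\pi_i}\subset K_i\cup S,\quad
|\{|\tilde v_i|>\Lambda\}|\le C\eta,\qquad\Lambda:=e^{C\log^2\e}.
\end{equation}
We can also arrange that $\pi_i=0$ outside $\Om$. Indeed, suppose that the
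non-exceptional part of $P_l\sm\Om$ has measure at least $\eta/m$. Then $a_l$ is
bounded by (\ref{affine}), and we replace it by zero, enlarging $\Lambda$. The
union of the other pieces has measure and perimeter at most $2\eta$ outside
$\overline\Om$. By (\ref{trace}), intersecting these pieces with $\Om$ adds at
most $C\eta$ to the jump set in $B_{1/2}$.

\step{Step 2: choice of a cube}
By the weak type inequality for the maximal function, there is a cube
$U=(-\rho,\rho)^n\subset B_{1/2}$, with $1/8<\rho<1/4$, such that
\begin{equation}\label{slab}
\hn\big((K\cup S)\cap B\cap\{\dist(\cdot,\partial U)<s\}\big)\le C\e s
\qquad\hbox{for all }s>0.
\end{equation}
For $\ell\le1/4$ let $\Sigma_\ell:=\partial U\cap\{\dist(\cdot,\partial\Om)<\ell\}$.
Since $\partial\Om$ is transversal to $\partial U$, a ball of radius $s\ge\ell$ meets
$\Sigma_\ell$ in a set of measure at most $C\ell s^{n-2}$. By Fubini's theorem, for
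$\ell\le s\le1/4$,
$$
\int_{\partial U}\vartheta(x,s)\,d\hn\le C\e s,\qquad
\int_{\Sigma_\ell}\vartheta(x,s)\,d\hn\le C\e\ell.
$$
By (\ref{iter}),
$F(x,\ell)\le C\ell^{n-\alpha}\big(\e^2+\sum_ss^{\alpha-1}\vartheta(x,s)^2\big)$ on
$\partial U$. Therefore
$$
\int_{\partial U}F(x,\ell)\,d\hn\le C\e\ell^{n-\alpha},\qquad
\int_{\Sigma_\ell}F(x,\ell)^{1/2}\,d\hn\le C\e\ell^{(n+1)/2}.
$$
Let $\Phi(\ell):=\int_{\partial U}X(x,\ell)^{1/2}\,d\hn$. Take square roots in
(\ref{decX}), integrate, and apply the Cauchy--Schwarz inequality to the term
$(\vartheta F)^{1/2}$. This gives
$$
\Phi(\tau\ell)\le\tau^{(n+1)/2}\Phi(\ell)+C\e\ell^{(n+1-\alpha)/2}.
$$
Since $\Phi(1/4)\le C\e$, it follows that $\Phi(\ell)\le C\e\ell^{(n+1-\alpha)/2}$.

Choose integers $k_0<k_1$ with $2^{-k_0}$ comparable to $\e$ and $2^{-k_1}$
comparable to $\e^{41}$. Subdivide $U$ into cubes of side $\ell_j:=\rho2^{-j}$. Let
$\D_j$ be the family of those that touch $\partial U$, and let $U_j$ be their
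union. Only cubes with $5\le j\le k_1$ will be used, and we say that they have
level $j$. Put $q^*:=5q\cap U$ and
$X_q:=\sup_{t\le T}\inf_\xi\|e_t-\xi\|^2_{3q}$. For $x\in\overline q\cap\partial U$
we have $5q\subset B_{6\ell_j}(x)$. Averaging over such $x$ we get
\begin{equation}\label{sums}
\sum_{q\in\D_j}\|e_i\|_{q^*}^2\lesssim\e2^{-j},\qquad
\sum_{q\in\D_j}X_q^{1/2}\le C\e\ell_j^{(3-n-\alpha)/2}\lesssim\e.
\end{equation}
The last inequality uses $n\le3$.

\step{Step 3: rigid motions depending linearly on the function}
Let $\mathcal W$ be the space of all $\varphi\in GSBD^2(U)$ that vanish outside
$\Om$ and satisfy $J_\varphi\subset K\cup S$. Call $q\in\D_j$ {\it good\/} if
$\hn((K\cup S)\cap q^*)\le\theta_0\ell_j^{n-1}$, with $\theta_0$ a small constant,
and {\it bad\/} otherwise. By (\ref{slab}) there are at most $C\e2^j$ bad cubes
in $\D_j$.

For every good $q$ there is a {\it linear\/} map $a_q$ from $\mathcal W$ to the
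rigid motions with the following property. For each $\varphi$ there is
$\omega_q\subset q^*$, with $|\omega_q|\le|q|/100$, such that
\begin{equation}\label{KP}
\begin{gathered}
\hn(\partial^*\omega_q)\le C\hn((K\cup S)\cap q^*),\\
\|\varphi-a_q(\varphi)\|_{L^2(q^*\sm\omega_q)}\le C\ell_j\|e(\varphi)\|_{q^*}.
\end{gathered}
\end{equation}
To see this we use slicing, as in \cite{CCF}. Scale so that $\ell_j=1$, and let
$\omega_q$ and $a$ be given by Theorem~\ref{CCS}. The pairs
$(x,y)\in q^*\times q^*$ for which the segment $[x,y]$ meets $K\cup S$ have measure
at most $C\theta_0$. Hence there is a set $Y\subset q^*$, independent of
$\varphi$ and with $|Y|\ge|q^*|/2$, such that for $x\in Y$ the segment misses
$K\cup S$ for three quarters of the points $y$. For a.e.\ such pair,
$$
|(\varphi-a)(x)\cdot(x-y)|\le C|(\varphi-a)(y)|+C\int_{[x,y]}|e(\varphi)|.
$$
Integrate over those $y$ that are not in $\omega_q$. They fill half of $q^*$, so
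$$
|(\varphi-a)(x)|\le C\|e(\varphi)\|_{q^*}
+C\int_{q^*}|e(\varphi)(y)|\,|x-y|^{1-n}dy.
$$
Thus $\|\varphi-a\|_{L^2(Y)}\le C\|e(\varphi)\|_{q^*}$. We take for $a_q(\varphi)$ the
$L^2(Y)$ projection of $\varphi$ onto the rigid motions.

If $3q\cap U\not\subset\Om$, then $\varphi$ vanishes on a fixed fraction of $q^*$,
and (\ref{KP}) holds with $a_q=0$. We make this choice for these cubes, and
we also set $a_q:=0$ for the bad cubes. Let $\mathcal B$ be the space of families
$b=(b_q)$ of rigid motions that vanish for both kinds of cubes. We give it the
Euclidean norm $|b|^2:=\sum_j\sum_{q\in\D_j}\ell_j^{-2}\|b_q\|^2_{L^2(q)}$. For
$z=(\varphi,b)\in\mathcal W\times\mathcal B$ let
$$
[z]^2:=\|e(\varphi)\|_U^2+|b-a(\varphi)|^2,\qquad a(\varphi):=(a_q(\varphi))_q.
$$
By (\ref{amp}) and (\ref{KP}), after enlarging $\Lambda$, we have
$|a(\tilde v_i)|\le\Lambda$.

\step{Step 4: cutting at the scale $2^{-k}$}
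Put $A_k:=\e2^{-k}$. We claim that there are subspaces
$\mathcal B\supset\mathcal B_{k_0}\supset\dots\supset\mathcal B_{k_1}$, with
$\operatorname{codim}\mathcal B_k\lesssim\e2^k$, which have the following property.
Let $z=(\varphi,b)$ with $b\in\mathcal B_k$ and $J_\varphi\subset K_i\cup S$. Then there
is $\psi\in\V$, compactly supported in $U$ and equal to $\varphi$ on $B_{1/16}$, such
that
\begin{equation}\label{cut}
\|e(\psi)\|\lesssim[z],\qquad\hn(J_\psi\sm K_i)\le CA_k.
\end{equation}
Moreover
\begin{equation}\label{work}
|(e_i|e(\varphi))_U|\lesssim A_k^{1/2}[z].
\end{equation}
It is enough to construct each $\mathcal B_k$ separately and then intersect.

Let $(\chi_q)_{q\in\D_j}$ be a partition of unity on $U_j$, with $\chi_q$ supported
in $3q$. Let $\sigma_j$ be a function on $U$ equal to $1$ on $U_{j+1}$ and to $0$
outside $U_j$. We take all their gradients bounded by $C/\ell_j$. Put
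$\varphi_j:=\sum_{q\in\D_j}\chi_qb_q$.

Our first condition is that $b_q=0$ for $q\in\D_5$, and also whenever $3q$ meets
$3q'$, where $q'$ is bad and the levels of $q,q'$ are consecutive and at most $k$.
These are at most $C\e2^k$ equations. Define
$$
R:=\sum_{5<j\le k}\sigma_j(\varphi_j-\varphi_{j-1})=\sum_{5<j\le k}\sum_{q\in\D_j}R_q,
\qquad R_q:=\sigma_j\chi_q\sum_{q'\in\D_{j-1}}\chi_{q'}(b_q-b_{q'}).
$$
Each $R_q$ is linear in $b$ and vanishes outside $3q\cap\Om$, and $R=\varphi_k$ on
$U_{k+1}$. Consider a pair $q,q'$ that contributes to $R_q$. If one of the two
cubes is bad, then $b_q=b_{q'}=0$. If both are good, then
$q\subset q^*\cap q'^*$, and (\ref{KP}) controls $b_q-b_{q'}$. Since there are
$O(|\log\e|)$ levels, we obtain
\begin{equation}\label{Rq}
\sum_q\|e(R_q)\|_U^2\lesssim[z]^2,\qquad\|e(R)\|_U\lesssim[z].
\end{equation}
Let $\omega$ be the union of the sets $\omega_q$ for the good $q\in\D_k$ and of the
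sets $q^*$ for the bad $q\in\D_k$. By (\ref{slab}) and (\ref{KP}),
$$
\hn(\partial^*\omega)\le CA_k,\qquad
\|\varphi-\varphi_k\|_{L^2(U_{k+1}\sm\omega)}\le C\ell_k[z].
$$
Since $\hn(S)\le A_k$, the function
$\psi:=(1-\sigma_{k+1})(\varphi-R)\one_{U\sm\omega}$ satisfies (\ref{cut}).

We turn to (\ref{work}). By (\ref{S}), $|(e_i|e(\psi))|\lesssim A_k^{1/2}[z]$. The
field $e(\varphi)-e(\psi)-e(R)$ has norm $\lesssim[z]$ and is supported in
$\bigcup_{q\in\D_k}q^*$. By (\ref{sums}), its product with $e_i$ obeys the same
bound. It remains to estimate $(e_i|e(R))_U$.

Call a cube $q$ with level in $(5,k]$ {\it active\/} if $X_q^{1/2}>2^{-k}$, and
{\it inactive\/} otherwise. By (\ref{sums}) the number of active cubes is
$\lesssim\e2^k$. The same bound holds for the number of maximal inactive cubes $Q$,
since each of them has level $6$ or an active parent. Moreover
$\sum_QX_Q\le2^{-k}\sum_QX_Q^{1/2}\lesssim A_k$. Let $R^Q:=\sum_{q\subset Q}R_q$. Our
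remaining conditions are
$$
R_q=0\ \hbox{ for every active }q,\qquad
\int_Ue(R^Q)\,dx=0\ \hbox{ for every }Q.
$$
Each of them amounts to a bounded number of linear equations for $b$. Under
these conditions $R=\sum_QR^Q$, and we may subtract a constant from $e_i$ on each
$3Q$. By (\ref{Rq}),
$$
|(e_i|e(R))_U|\le\sum_QX_Q^{1/2}\|e(R^Q)\|_U\lesssim A_k^{1/2}[z].
$$
The claim is proved.

\step{Step 5: counting}
Let $\mu:=\e^{50}\Lambda^{-2}$ and $\|z\|_*^2:=[z]^2+\mu|b|^2$. Put
$z_i:=(\tilde v_i,a(\tilde v_i))$ and $p_i:=(\pi_i,a(\pi_i))$, so that $[p_i]=0$. Define
$$
H_i:=(\{0\}\times\mathcal B)+\operatorname{span}\{z_1,\dots,z_i\},\qquad
Z_i:=\operatorname{span}\{p_1,\dots,p_i\}.
$$
Modulo null vectors, the $H_i$ are increasing Euclidean spaces for $\|\cdot\|_*$. Let
$L_kz$ be the projection of $b$ onto $\mathcal B_k^\perp$, and let
$G_i^k:=(L_k|_{H_i})(L_k|_{H_i})^*$. Since $\mu|b|^2\le\|z\|_*^2$ and
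$\|(0,b)\|_*^2\le2|b|^2$,
$$
\tfrac12I\le G_0^k\le G_1^k\le\dots\le G_N^k\le\mu^{-1}I.
$$
Consider the nonnegative numbers
$$
\Delta_i^k:=\log\det G_i^k-\log\det G_{i-1}^k+2(\dim L_kZ_i-\dim L_kZ_{i-1}).
$$
As $\log(1/\mu)\le C\log^2\e$, we have
\begin{equation}\label{count}
\sum_i\Delta_i^k\le(2+\log(2/\mu))\operatorname{codim}\mathcal B_k\lesssim\e2^k.
\end{equation}

Fix $i$. Let $P_i$ be the projection onto $H_i\ominus H_{i-1}$, and let
$z=(\varphi,b):=P_iz_i\in z_i+H_{i-1}$. Suppose that $\Delta_i^k\le1$. Then there is
$p^k\in Z_{i-1}$ with $L_kp^k=L_kp_i$. Moreover
$$
L_kz\otimes L_kz\le\|z\|_*^2(G_i^k-G_{i-1}^k)\le\|z\|_*^2(e^{\Delta_i^k}-1)G_{i-1}^k.
$$
Hence the element $z^k\in H_{i-1}$ of least norm with $L_kz^k=L_kz$ satisfies
\begin{equation}\label{zk}
\|z^k\|_*^2=(G_{i-1}^k)^{-1}L_kz\cdot L_kz\le2\Delta_i^k\|z\|_*^2.
\end{equation}

\step{Step 6: the corrections}
If $\Delta_i^{k_0}>1$, let $\zeta_i:=(v_i-\hat v_i)\one_{B_{\rho'}}$, with $\hat v_i$ and the
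radius $\rho'$ given by Lemma~\ref{repl}. The $i$-th term of the sum in the
statement is then at most $C\e^2\le CA_{k_0}\Delta_i^{k_0}$.

Otherwise let $k\le k_1$ be the largest integer such that $\Delta_i^h\le1$ for
$k_0\le h\le k$. Write
$$
z=z^{k_0}+\sum_{k_0\le h<k}(z^{h+1}-z^h)+(z-z^k).
$$
Here $z^{h+1}-z^h\in\ker L_h$ and $z-z^k\in\ker L_k$, so (\ref{work}) applies to these
terms. For $z^{k_0}$ we use $\|e_i\|_U^2\le\e^2\le CA_{k_0}$. With (\ref{zk}) this gives
$$
|(e_i|e(\varphi))_U|\lesssim\Big(\sum_{h=k_0}^kA_h\Delta_i^h+A_k\Big)^{1/2}\|z\|_*.
$$
If $k<k_1$, then $A_k\le2A_{k+1}\Delta_i^{k+1}$. Let $f_i\in H_N$ represent the
functional $(\varphi',b')\mapsto(e(\tilde g_i)|e(\varphi'))_U$. Since $z=P_iz_i$,
$$
\|z\|_*^2=(e_i|e(\varphi))_U-(e(\tilde g_i)|e(\varphi))_U+\mu\,a(\tilde v_i)\cdot b.
$$
The last two terms are bounded by $(\|P_if_i\|_*+\e^{25})\|z\|_*$. Therefore
\begin{equation}\label{cost}
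\|z\|_*^2+A_k\lesssim\sum_{h=k_0}^{k_1}A_h\Delta_i^h+A_{k_1}+\|P_if_i\|_*^2+\e^{50}.
\end{equation}
Let $\zeta_i$ be the function $\psi$ that Step 4 associates with
$z-z^k+p_i-p^k\in\ker L_k$. On $B_{1/16}$ the function $v_i-\zeta_i$ is a linear
combination of the $\tilde v_j$ and $\pi_j$ with $j<i$. Hence $w_i-\zeta_i$ jumps there
only on $K_{i-1}\cup S$. By (\ref{cut}) and (\ref{zk}), the $i$-th term of the sum in
the statement is $\lesssim\|z\|_*^2+A_k$.

We now sum (\ref{cost}) over $i$. By (\ref{count}),
$\sum_i\sum_hA_h\Delta_i^h\lesssim\e^2$. Moreover $N(A_{k_1}+\e^{50})\le C\e^2$. The
projections $P_i$ are mutually orthogonal, so Minkowski's inequality and (\ref{H})
give
$$
\Big(\sum_i\|P_if_i\|_*^2\Big)^{1/2}\le\|f_1\|_*+\sum_{j\ge2}\|f_j-f_{j-1}\|_*
\le C\sqrt r\le C\e.
$$
The total is $\lesssim\e^2$, and hence at most $\e^{1.99}$ for small $\e$.
\end{proof}

\section{CLOSEDNESS OF THE CRACKS}\label{closed}

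The energy balance shows that the crack formed in a short time interval is
almost minimal. This turns Proposition~\ref{heal} into an estimate of its area.

\begin{lemma}\label{family}
Let $B_{s_l}(x_l)$ be finitely many disjoint balls that satisfy the hypotheses of
Proposition~\ref{heal} with the same $\e$. Then
$$
\sum_l\hn(K\cap B_{s_l/16}(x_l))\le3\,\e^{1.99}\sum_ls_l^{n-1}+C\e^{20}.
$$
\end{lemma}
\begin{proof}
Let $N:=\lfloor\e^{-40}\rfloor$. Choose the times so that
$V_i:=\int_{t_{i-1}}^{t_i}\|e(\dot g)\|\,dt\le C/N$ for $i\ge2$. Put $V_1:=0$ and
$D_i:=\hn(K_i\sm K_{i-1})$. Let $\zeta\in\V$ and $v:=w_i-\zeta$.

For $i\ge2$, test (\ref{stab}) at time $t_{i-1}$ with $v$ and use (\ref{bal}). Then
\begin{align*}
\|e_i\|^2+D_i\le{}&\|e_i-e(\zeta)\|^2+\hn(J_v\sm K_{i-1})\\
&+2\int_{t_{i-1}}^{t_i}(e_t-e_i+e(\zeta)|e(\dot g(t)))\,dt+V_i^2.
\end{align*}
For $i=1$ the same inequality, without the second line, follows from (b). By
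(\ref{cont}), $\|e_t-e_i\|\le V_i+D_i^{1/2}$ for $t_{i-1}\le t\le t_i$. By (\ref{S}),
$2|(e_i|e(\zeta))|\le\|e(\zeta)\|^2+\hn(J_\zeta\sm K_i)$. Finally,
$$
\hn(J_v\sm K_{i-1})\le D_i-\hn((K_i\sm K_{i-1})\sm J_v)+\hn(J_\zeta\sm K_i).
$$
Combining these inequalities we find
$$
\hn((K_i\sm K_{i-1})\sm J_v)\le3\|e(\zeta)\|^2+2\hn(J_\zeta\sm K_i)+4V_i^2+2V_iD_i^{1/2}.
$$
Take for $\zeta$ the sum, over the balls, of the functions $\zeta_i$ of
Proposition~\ref{heal}. Then sum over $i$. The conclusion follows, because the
balls avoid $K_0$ and $\sum_i(V_i^2+V_iD_i^{1/2})\le CN^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For small $y>0$ let $\e:=y^{0.53}$. Call a ball $B_s(x)$ {\it $y$-exceptional\/} if it
satisfies the hypotheses of Proposition~\ref{heal} and
$$
\hn(K\cap B_{s/16}(x))>y^{1.05}s^{n-1}.
$$
We have $3\e^{1.99}\le y^{1.05}/2$ for small $y$. By Lemma~\ref{family}, every disjoint
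family of $y$-exceptional balls satisfies $\sum_ls_l^{n-1}\le y^9$. Let $\mathcal N_y$ be
the union of the balls $B_{y^{-3}s}(x)$ over all $y$-exceptional balls $B_s(x)$. By the
Vitali covering lemma, its Hausdorff content satisfies
\begin{equation}\label{content}
\hn_\infty(\mathcal N_y)\le Cy^{-6}y^9\le y.
\end{equation}
Fix a small $y_0$ and put $y_{m+1}:=y_m^{1.04}$. Let $x_0\in O$ be a point such that
$\theta(x_0,r)\to0$ as $r\to0$ and $x_0\notin\bigcup_m\mathcal N_{y_m}$. We show that
$x_0\notin\operatorname{spt}(\hn\res K)$.

By (\ref{iter}), $\delta(x_0,r)\to0$. Choose $R_0$ such that $\theta(x,R_0)\le y_0$ and
$\delta(x,R_0)\le y_0$ for all $x\in B_{R_0}(x_0)$. Put $R_{m+1}:=y_m^{1/10}R_m$. We prove
by induction that
\begin{equation}\label{ind}
\theta(x,R_m)\le y_m,\qquad\delta(x,R_m)\le y_m\qquad\hbox{for all }x\in B_{R_0}(x_0).
\end{equation}
Assume (\ref{ind}), and write $y:=y_m$ and $R:=R_{m+1}$. We have $\theta(x,s)\le y^{0.8}$
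for $R\le s\le R_m$. By (\ref{iter}) with $\alpha\le1/4$,
$$
\delta(x,300R)\le Cy^{1.075}+Cy^{1.6}.
$$
In particular $\delta(x,R)\le y_{m+1}$. If $B_{16R}(x)$ does not meet $\overline\Om$, then
$\theta(x,R)=0$. Otherwise there is a ball $B_s(x')\subset B_{300R}(x)$, with
$B_R(x)\subset B_{s/16}(x')$, which is contained in $\Om$ or centred on $\partial\Om$.
Indeed we can take $B_{16R}(x)$ itself, or else a point
$x'\in\partial\Om\cap B_{16R}(x)$ and $s=272R$. For this ball
$$
\theta(x',s)\le Cy^{0.8}\le\e,\qquad\delta(x',s)\le Cy^{1.075}\le\e^2.
$$
Moreover $R_0/R=\prod_{l\le m}y_l^{-1/10}\le y^{-2.6}$, so that $|x'-x_0|<y^{-3}s$. As
$x_0\notin\mathcal N_y$, the ball is not $y$-exceptional. Hence
$\theta(x,R)\le Cy^{1.05}\le y_{m+1}$, and (\ref{ind}) is proved.

The rectifiable set $K$ has positive density at $\hn$-a.e.\ one of its points. Thus
(\ref{ind}) gives $\hn(K\cap B_{R_0}(x_0))=0$, as claimed.

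On the other hand, $\theta(x,r)\to0$ for $\hn$-a.e.\ $x\notin K$. By (\ref{content}), the
set $O\cap\operatorname{spt}(\hn\res K)\sm K$ has Hausdorff content at most $\sum_my_m$.
Letting $y_0\to0$ we conclude that it is $\hn$-null. Countably many sets $O$ cover
$\Om\sm K_0$, or $\overline\Om\sm K_0$ under (\ref{H}). Since $K_0\subset K$ and
$\hn(K\sm K^*(T))=0$, this proves the two equalities in the statement.

The compact sets $K^*(t)$ are increasing and contain $K_0$. The energy is not
affected by $\hn$-null sets. Hence, under (\ref{H}), $K^*$ satisfies (a)--(f).
\end{proof}

\begin{remark}\label{scalar}{\rm
Both theorems hold, with the same proofs, for a scalar displacement with bulk
energy $\int_\Om|\nabla u|^2dx$, which for $n=2$ is the energy of \cite{DT}. One
replaces $GSBD^2$ by $GSBV^2$, $e(u)$ by $\nabla u$, and rigid motions by constants.
The scalar forms of Theorems~\ref{CCS}, \ref{CC}, and \ref{PK} follow by applying
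them to $(u,0,\dots,0)$. Indeed, by (\ref{affine}), the gradient of a rigid motion is
controlled by its last $n-1$ components on any set of positive measure. In this
setting Theorem~\ref{main1} is due to \cite{FL}, and the existence of strong
solutions for $n=2$ is due to \cite{BG}. The case $n=3$ of Theorem~\ref{main2} is new.}
\end{remark}

\end{document}
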